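\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bnu}{\boldsymbol\nu}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

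\title[A Sharp Sieve for Sums of Two Prime Squares]{A Sharp Sieve for Sums of Two Prime Squares and the Multiplication Table Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many sums of two prime squares a sequence is forced to contain by its level of distribution. Under mild local and size conditions, every sequence of level $x^{\vartheta}$, $\vartheta>1/2$, has a proportion at least $(\log x)^{-3-2\delta-o(1)}$ of its mass on such sums, where $\delta=0.086\ldots$ is the multiplication table constant. The exponent is best possible for every $\vartheta<1$. The method shows that every large $N\equiv4\pmod{24}$ has at least $N/(\log N)^{5.173}$ representations as a sum of four prime squares. It also shows that almost all intervals of length $(\log x)^{3.173}$ contain a sum of two prime squares. We prove the same results for a square plus a prime square, with $1+\delta$ in place of $3+2\delta$.
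\end{abstract}

\maketitle

\section{Introduction}

Write $\CP$ for the primes and $\chi_4$ for the non-principal character modulo $4$. The circle $a^2+b^2=n$ carries $4r_0(n)$ lattice points, where $r_0(n)=\sum_{d\mid n}\chi_4(d)$. Requiring one or both coordinates to be prime leads to
$$r_1(n):=\#\{(p,b)\in\CP\times\N: p^2+b^2=n\},\qquad r_2(n):=\#\{(p,q)\in\CP^2:p^2+q^2=n\}.$$
For $j=1,2$, the mean of $r_j$ up to $x$ has order $(\log x)^{-j}$.

The second moment of $r_2$ was studied by Erd\H{o}s \cite{Er} and Rieger \cite{Ri}, and the third by Blomer--Br\"udern \cite{BB}. Sabuncu \cite{Sa} bounded all the moments, conditionally from below, and Gou \cite{Gou} has since found their order unconditionally. Sabuncu also conjectured that, for fixed $r\geq3$, the integers with exactly $r$ representations $p^2+q^2$, $p<q$, have density $(\log x)^{-\theta_2+o(1)}$. Here
\begin{equation}\label{theta}
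\theta_1:=1+\delta,\qquad\theta_2:=3+2\delta,\qquad\delta:=1-\frac{1+\log\log2}{\log2}=0.086071\ldots
\end{equation}
Granville--Sabuncu--Sedunova \cite{GSS} then proved that the integers with $r_1(n)\geq2$ have density $(\log x)^{-\theta_1+o(1)}$.

The classical additive questions about $r_2$ ask whether its support meets another given set. Very recently Green--Peluse \cite{GP} proved that every large $N\equiv4\pmod{24}$ is a sum of four prime squares; they report a simultaneous related proof by Ding, Li, Liu, Sun and Zhao. They obtain $\gg N(\log N)^{-C}$ representations, with $C$ unspecified. Sun \cite{Sun} used a related construction and the half-dimensional sieve to treat two primes and two almost primes.

In this paper we solve the underlying sieve problem for an arbitrary sequence, up to a factor $(\log x)^{o(1)}$. The answer is given by the exponents \eqref{theta}. Put
$$\CN:=\{n\in\N:\ n\equiv2\ (\mathrm{mod}\ 24),\ n\equiv\pm2\ (\mathrm{mod}\ 5)\}.$$
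This set contains every $p^2+q^2$ with $p,q>5$ that is not a multiple of $5$.

\begin{definition}
Let $(a_n)$ be a non-negative sequence, depending on $x$ and supported on $\CN\cap[1,x]$. It is \emph{regular of level $Q$ and mass $X$} if, for some constant $C$ and some multiplicative function $g$, the following hold.
\begin{enumerate}
\item[(R1)] $X\geq x(\log x)^{-C}$ and $\sum_na_n^2\leq x(\log x)^C$.
\item[(R2)] $0\leq g(p)\leq\min(C/p,1-1/C)$ for $p\geq7$, and
$$\sum_{(\log x)^2<p\leq x}\Big|g(p)-\frac1p\Big|\leq\frac C{\log x}.$$
\item[(R3)] For every fixed $A$,
$$\sum_{\substack{d\leq Q\\ \gcd(d,30)=1}}\mu^2(d)\Big|\sum_{d\mid n}a_n-g(d)X\Big|\ll_A\frac{x}{(\log x)^A}.$$
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Fix $j\in\{1,2\}$, $\frac12<\vartheta<1$ and $\varepsilon>0$, and let $x$ be large.
\begin{enumerate}
\item[(a)] Every regular sequence of level $x^\vartheta$ and mass $X$ satisfies
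$$\sum_{n:\ r_j(n)\geq1}a_n\geq\frac{X}{(\log x)^{\theta_j+\varepsilon}}.$$
\item[(b)] There is a regular sequence of level $x^\vartheta$ and mass $X=x/60$, with $0\leq a_n\leq2$, such that
$$\sum_na_nr_j(n)\leq\frac{X}{(\log x)^{\theta_j-\varepsilon}}.$$
\end{enumerate}
\end{theorem}

Thus a level of distribution detects sums of two prime squares, although it cannot detect primes. Relative to the expected count, the loss is $(\log x)^{1+2\delta+o(1)}$ in the worst case. For $r_1$ it is $(\log x)^{\delta+o(1)}$.

Part (a) survives at level $x^{1/2-o(1)}$ if one further upper bound is known (Proposition \ref{sieveprop}). This gives the following.

\begin{theorem}\label{apps}
Fix $\varepsilon>0$, and let $N$ and $x$ be large.
\begin{enumerate}
\item[(a)] If $N\equiv4\pmod{24}$, then $N=p_1^2+p_2^2+p_3^2+p_4^2$ has at least $N(\log N)^{-5-2\delta-\varepsilon}$ solutions in primes, and $N=p_1^2+p_2^2+p_3^2+b^2$ has at least $N(\log N)^{-3-\delta-\varepsilon}$ solutions with $b\in\N$.
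\item[(b)] If $N$ is odd and $N\not\equiv2\pmod3$, then $N=p_1+p_2^2+p_3^2$ has at least $N(\log N)^{-4-2\delta-\varepsilon}$ solutions in primes.
\item[(c)] If $h$ is a fixed odd integer with $h\not\equiv1\pmod3$, then at least $x(\log x)^{-4-2\delta-\varepsilon}$ primes up to $x$ have the form $p^2+q^2+h$.
\end{enumerate}
\end{theorem}

The same exponents appear in short intervals.

\begin{theorem}\label{short}
Fix $j\in\{1,2\}$ and $\varepsilon>0$. There is $c>0$ such that, for all but $o(x)$ integers $t\leq x$, the interval $(t,t+(\log x)^{\theta_j+\varepsilon}]$ contains an integer $n$ with $r_j(n)\geq(\log x)^c$.
\end{theorem}

For integers with this many representations, the exponent $\theta_1$ is optimal by \cite{GSS}, and $\theta_2$ is the one suggested by Sabuncu's conjecture. We know of no earlier statement placing sums of two prime squares in almost all intervals of polylogarithmic length.

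\begin{table}[h]
\caption{Exponents of the logarithm}
\begin{tabular}{|l|c|c|}
\hline
Problem & Expected & Proved here\\ \hline
$N=p_1^2+p_2^2+p_3^2+p_4^2$ & $4$ & $5.173$\\
$N=p_1^2+p_2^2+p_3^2+b^2$ & $3$ & $3.087$\\
$N=p_1+p_2^2+p_3^2$ & $3$ & $4.173$\\
$p^2+q^2$ in almost all intervals & $2$ & $3.173$\\ \hline
\end{tabular}
\end{table}

\begin{remark}
We do not reach the expected exponents in the table, and we do not prove the asymptotic formulas conjectured in \cite{Sa,GSS}. Theorem \ref{main}(b) shows that a higher level of distribution, on its own, would not improve Theorem \ref{apps}.
\end{remark}

\begin{remark}
Averaging over the Gaussian divisors of an integer with many prime factors, and then using the Gowers uniformity of the primes, is the idea of \cite{GP}. Doing this on one side of the equation only, with the half-dimensional sieve on the other, follows \cite{Sun}; that use of the sieve goes back to Iwaniec \cite{Iw1,Iw2} and Greaves \cite{Gr}. Concatenation of box norms was brought to Gaussian problems by Green--Sawhney \cite{GS}. Our contributions are Proposition \ref{key}, which works at the critical number of prime factors and still saves any power of $\log x$, and the extremal construction of Section \ref{upper}.
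\end{remark}

Section \ref{heur} explains the exponents, and Section \ref{prelim} collects our tools. Proposition \ref{key} is reduced to two lemmas in Section \ref{counting}, and these are proved in Sections \ref{uniform} and \ref{local}. Sections \ref{upper} and \ref{lower} contain the proofs of Theorems \ref{main} and \ref{apps}, and Section \ref{shortsec} that of Theorem \ref{short}.

\section{Heuristics for the Exponents}\label{heur}

This section is motivation only, apart from the identity \eqref{lambda}. We use the random model of \cite{Sa,GSS}. A sum of two squares with $k$ prime factors has about $2^k$ representations, and each has a chance of about $(\log x)^{-j}$ of being counted by $r_j$. The threshold is therefore $k=\lambda\log\log x$, where $\lambda:=j/\log2$. A direct calculation gives
\begin{equation}\label{lambda}
\theta_j=1-\lambda+\lambda\log(2\lambda)=j+1-\lambda+\lambda\log\lambda .
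\end{equation}
So the number of sums of two squares at the threshold is roughly
$$\frac{x}{\log x}\cdot\frac{(\frac12\log\log x)^k}{k!}=x(\log x)^{-\theta_j+o(1)}.$$
Above the threshold, nearly every sum of two squares in $\CN$ should be represented, and a sieve can find these. Below it, the represented integers form a sparse and irregular subset, which a sequence should be able to avoid.

Two difficulties arise in reaching the threshold. First, when $2^k=(\log x)^{j+\eta}$, a variance estimate leaves an exceptional proportion $(\log x)^{-\eta}$. A sequence as thin as the primes could lie inside the exceptional set, so we need moments of every order. Second, the $k$ primes must be allowed to be as large as $\exp((\log x)^{1-\eta})$. The loss of any power of their product would then exceed the saving that we have in the Gowers norm. We avoid such a loss by averaging over the $k$ primes.

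\section{Preliminary Results and Notation}\label{prelim}

We write $L=\log x$ and $L_2=\log\log x$. The letter $A$ denotes an arbitrarily large fixed number. Implied constants may depend on all fixed parameters and are ineffective, except that the constant in an exponent $O(\eta)$ is absolute. The least and greatest prime factors of $n$ are $P^-(n)$ and $P^+(n)$, with $P^-(1)=\infty$. The imaginary unit is $\ii$.

We use freely the upper bound sieve and the fundamental lemma \cite[Chapter 6]{FI}, and the bound $\sum_{n\leq t}f(n)\ll\frac{t}{\log t}\exp(\sum_{p\leq t}f(p)/p)$ for multiplicative $0\leq f\leq\tau^{O(1)}$. Our first lemma is Brun's pure sieve, which is immediate from the Bonferroni inequalities.

\begin{lemma}\label{brun}
Let $E_p$ be events in a finite measure space, indexed by a finite set of primes. Suppose that $\bigcap_{p\mid d}E_p$ has measure $Yg(d)+R_d$ for each product $d$ of distinct primes from this set. If $g$ is multiplicative, $0\leq g(p)\leq1$ and $\sum_pg(p)\ll L_2$, then the set where no $E_p$ occurs has measure
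$$Y\prod_p(1-g(p))+O\Big(YL^{-A}+\sum_{\omega(d)\leq L_2^2}|R_d|\Big).$$
\end{lemma}

The next is the half-dimensional sieve; see \cite{Iw2} or \cite[Theorem 11.13]{FI}.

\begin{lemma}\label{half}
Let $b_n\geq0$ and let $\mathcal Q$ be a set of primes below $z_1$. Write $\sum_{d\mid n}b_n=g(d)Y+R_d$ for products $d$ of distinct primes of $\mathcal Q$, where $g$ is multiplicative and $0\leq g(p)<1$. Suppose that
$$\prod_{p\in\mathcal Q,\ w_1\leq p<w_2}(1-g(p))^{-1}\leq\Big(\frac{\log w_2}{\log w_1}\Big)^{1/2}\Big(1+\frac{O(1)}{\log w_1}\Big)\qquad(2\leq w_1<w_2\leq z_1).$$
Then, for $1\leq s\leq2$, the sum of $b_n$ over the $n$ with no prime factor in $\mathcal Q$ is at least
$$Y\prod_{p\in\mathcal Q}(1-g(p))\big(f(s)-O((\log z_1)^{-1/10})\big)-\sum_{d\leq z_1^s}|R_d|,$$
where $f(s)=(e^\gamma/\pi s)^{1/2}\int_1^s(t(t-1))^{-1/2}dt\gg\sqrt{s-1}$.
\end{lemma}

Put $T=\lceil\sqrt x\rceil$ and $w=\exp((\log T)^{1/10})$. For $|n|\leq T$ set
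$$\Lambda'(n):=1_{|n|\in\CP}\log|n|,\qquad\Lambda^\sharp(n):=\prod_{p\leq w}\frac{1_{p\nmid n}}{1-1/p},$$
and let both functions vanish for $|n|>T$. The following is due to Leng \cite{Le} and rests on the inverse theorem of Leng--Sah--Sawhney \cite{LSS}; see also \cite{GS}. Proper prime powers have a negligible effect.

\begin{lemma}\label{leng}
For every fixed $s$, the normalised Gowers norm on $\{1,\dots,T\}$ satisfies $\|\Lambda'-\Lambda^\sharp\|_{U^s[T]}\ll L^{-A}$.
\end{lemma}

For short intervals we need a theorem of Tolev \cite{To}.

\begin{lemma}\label{tolev}
Let $\varrho_a(q)$ be the number of solutions of $u^2+v^2\equiv a\pmod q$. For $t\geq2$,
$$\sum_{m\leq t,\ m\equiv a\,(q)}r_0(m)=\frac\pi4\frac{\varrho_a(q)}{q^2}t+O\big((q^{1/2}+t^{1/3})\gcd(a,q)^{1/2}\tau(q)^4\log^4t\big).$$
\end{lemma}

Finally we need box norms. Let $f$ be a function from a finite abelian group to $[-1,1]$, and let $\bmu=(\mu_1,\dots,\mu_s)$, $s\geq1$, be probability measures on the group. We write $h\sim\bmu$ if the $h_i$ are independent and $h_i$ is the difference of two independent samples from $\mu_i$. With $n$ uniform on the group, put
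$$\Delta_hf(n):=\prod_{\epsilon\in\{0,1\}^s}f(n+\epsilon\cdot h),\qquad[f]_{\bmu}:=\E_{h\sim\bmu}\E_n\Delta_hf(n)\in[0,1].$$
Then $[f]_{\bmu,\bnu}=\E_{h\sim\bnu}[\Delta_hf]_{\bmu}$. For functions $f_\epsilon$ with values in $[-1,1]$, the Gowers--Cauchy--Schwarz inequality gives
\begin{equation}\label{gcs}
\Big|\E_{h\sim\bmu}\E_n\prod_\epsilon f_\epsilon(n+\epsilon\cdot h)\Big|\leq[f_0]_{\bmu}^{1/2^s}.
\end{equation}
The next lemma and its proof are due to Kuca \cite{Ku} and Kravitz--Kuca--Leng \cite{KKL}. We include the argument in the form we need.

\begin{lemma}\label{concat}
Let $\mu_1,\dots,\mu_s,\nu_1,\dots,\nu_r$, with $s+r\geq1$, be probability measures depending on a random parameter $\omega$, and let $\omega_1,\omega_2,\dots$ be independent copies of $\omega$. There are $C\geq1$ and measures $\kappa_1,\dots,\kappa_t$, each of the form $\nu_i(\omega_a)$ or $\mu_i(\omega_a)*\mu_i(\omega_b)$ with $a\neq b$, such that
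$$\big(\E[f]_{\bmu,\bnu}\big)^C\leq\E[f]_{\kappa_1,\dots,\kappa_t}$$
for all $f$. The numbers $C,t$ and the pattern of indices depend only on $s$ and $r$.
\end{lemma}

\begin{proof}
We first show that, for a single measure $\mu$,
\begin{equation}\label{onestep}
\big(\E[f]_{\mu,\bnu}\big)^{2\cdot4^r}\leq\E[f]_{\mu*\mu',\bnu,\bnu'},
\end{equation}
where a dash denotes evaluation at an independent copy $\omega'$. We have
$$[f]_{\mu,\bnu}=\E_nf(n)\,\E_{h\sim\mu}f(n+h)B_h(n),\qquad B_h(n):=\E_{u\sim\bnu}\prod_{\epsilon\neq0}\Delta_hf(n+\epsilon\cdot u).$$
Cauchy--Schwarz in $n$ gives
$$\big(\E[f]_{\mu,\bnu}\big)^2\leq\E\,\E_{h\sim\mu,\,h'\sim\mu'}\E_nf(n+h)f(n+h')B_h(n)B'_{h'}(n).$$
Note that $h'-h\sim\mu*\mu'$. For $r=0$ this is \eqref{onestep}. For $r\geq1$, the average over $n$ has the shape \eqref{gcs} for the list $(\bnu,\bnu')$, with some $f_\epsilon$ equal to $1$. It is therefore at most $[\Delta_{h'-h}f]_{\bnu,\bnu'}^{1/4^r}$, and Jensen's inequality gives \eqref{onestep}.

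We now induct on $s$, for all $r$ at once. The case $s=0$ is trivial. Applying \eqref{onestep} with $\mu=\mu_s$ leads to the list
$$\mu_1,\dots,\mu_{s-1},\quad\mu_s*\mu_s',\ \bnu,\quad\mu_1',\dots,\mu'_{s-1},\ \bnu'.$$
Fix $\omega'$ and $h\sim(\mu_1',\dots,\mu_{s-1}',\bnu')$. Apply the induction hypothesis in $\omega$ to $\Delta_hf$, with $(\mu_s*\mu_s',\bnu)$ in the role of $\bnu$, and then average over $\omega'$ and $h$ by Jensen's inequality. Every measure in the new list has the required form, except for $\mu_1',\dots,\mu'_{s-1}$. Now fix all the copies of $\omega$ and apply the induction hypothesis in $\omega'$, with all the other measures in the role of $\bnu$.
\end{proof}

\section{Finding Prime Representations}\label{counting}

Fix $j\in\{1,2\}$ and $0<\eta<1/100$, and put
$$y=\exp(L^\eta),\qquad z=\exp(L^{1-\eta}),\qquad k=\Big\lceil\frac{(j+\eta)L_2}{\log2}\Big\rceil,\qquad H=\sum_{\substack{y<p\leq z\\ p\equiv1\,(4)}}\frac1p .$$
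Thus $2^k\asymp L^{j+\eta}$ and $H=(\frac12-\eta)L_2+O(1)$. Let $\CD_0$ be the set of products of $k$ distinct primes $p\equiv1\pmod4$ from $(y,z]$. Its elements are $x^{o(1)}$. By Stirling's formula and \eqref{lambda},
\begin{equation}\label{mass}
\sum_{D\in\CD_0}\frac1D\sim\frac{H^k}{k!}=L^{1-\theta_j+O(\eta)}.
\end{equation}
For $\CD\subset\CD_0$ define
$$\CF(\CD):=\{n\in\CN\cap[1,x]:\ n=2Dm,\ D\in\CD,\ P^-(m)>z,\ r_0(m)>0\}.$$

\begin{prop}\label{key}
For every $A$ there is $\CD\subset\CD_0$ with $\sum_{D\in\CD}1/D\sim H^k/k!$ such that all but $O(xL^{-A})$ of the $n\in\CF(\CD)$ satisfy $r_j(n)\geq L^{\eta/2}$.
\end{prop}

We choose $D$ at random. Take independent Gaussian primes $\pi_1,\dots,\pi_k$ whose norms are primes in $(y,z]$, each such $\pi$ having probability $1/(8H|\pi|^2)$. Condition on the norms being distinct, which has probability $1-o(1)$. Then $D=|\pi_1\cdots\pi_k|^2$ takes each value in $\CD_0$ with probability proportional to $1/D$.

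For $\sigma\in\{\pm1\}^k$, let $\alpha_\sigma$ be the product of the $\pi_i$ with $\sigma_i=1$ and the $\overline{\pi_i}$ with $\sigma_i=-1$. It has norm $D$ and coprime coordinates. For $\beta\in\Z[\ii]$ put
$$F(\beta):=\begin{cases}\Lambda'(\Re\beta)1_{|\Im\beta|\leq T},&j=1,\\ \Lambda'(\Re\beta)\Lambda'(\Im\beta),&j=2,\end{cases}\qquad U(\zeta):=2^{-k}\sum_\sigma F(\alpha_\sigma\zeta).$$
Define $F^\sharp$ and $U^\sharp$ in the same way, with $\Lambda^\sharp$ in place of $\Lambda'$. Call $\zeta\in\Z[\ii]$ \emph{admissible} if $D|\zeta|^2\in\CN\cap[1,x]$ and $|\zeta|^2$ has no odd prime factor up to $w$. We treat the uniform part $U-U^\sharp$ and the local part $U^\sharp$ separately.

\begin{lemma}\label{unif}
For every fixed integer $M\geq1$,
$$\E\,\frac Dx\sum_{\zeta\in\Z[\ii]}\big(U(\zeta)-U^\sharp(\zeta)\big)^{2M}\ll L^{-\eta M}L_2^{O(1)}.$$
\end{lemma}

\begin{lemma}\label{loc}
With probability $1-o(1)$, all but $O(xL^{-A}/D)$ admissible $\zeta$ satisfy $U^\sharp(\zeta)\gg L_2^{-4}$.
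\end{lemma}

\begin{proof}[Proof of Proposition \ref{key}]
Take $M$ large in Lemma \ref{unif}. By Markov's inequality, with probability $1-o(1)$ at most $xL^{-A}/D$ points $\zeta$ have $|U(\zeta)-U^\sharp(\zeta)|>L_2^{-5}$. Let $\CD$ consist of the $D$ arising from some tuple $(\pi_i)$ for which both this and the conclusion of Lemma \ref{loc} hold. Then $\sum_{D\in\CD}1/D\sim H^k/k!$. Fix one such tuple for each $D\in\CD$.

If $n=2Dm\in\CF(\CD)$, then $2m=|\zeta|^2$ with $\zeta$ admissible. Apart from $\ll xL^{-A}\sum_D1/D\ll xL^{1-A}$ values of $n$, we have $U(\zeta)\gg L_2^{-4}$. Since $F\leq L^j$ and the points $\alpha_\sigma\zeta$ are distinct, this gives $r_j(n)\gg2^kL^{-j}L_2^{-4}\gg L^\eta L_2^{-4}$.
\end{proof}

\section{The Uniform Part of $U$}\label{uniform}

For $\sigma\neq\sigma'$, let $u=a+\ii b$ be the product of those factors of $\alpha_\sigma$ at which $\sigma$ and $\sigma'$ differ. Then
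\begin{equation}\label{res}
\Re(\alpha_\sigma\overline{\alpha_{\sigma'}})=\frac D{|u|^2}(a-b)(a+b),\qquad\Im(\alpha_\sigma\overline{\alpha_{\sigma'}})=\frac D{|u|^2}\,2ab .
\end{equation}
Both are non-zero, because $|u|^2>1$ is odd and squarefree. Let $\Xi$ be the product of $2D$ and all the numbers \eqref{res}. Then $\log|\Xi|\leq L^6$.

\begin{lemma}\label{gvn}
Fix $r\geq1$, and let $\sigma^{(1)},\dots,\sigma^{(r)}$ be distinct. Let $f_i,g_i$ be real functions supported on $[-T,T]$, bounded by $L^{O(1)}$ and independent of the random primes. If one of them is $\Lambda'-\Lambda^\sharp$, then
$$\E\,\frac Dx\Big|\sum_{\zeta\in\Z[\ii]}\prod_{i=1}^rf_i(\Re\alpha_{\sigma^{(i)}}\zeta)\,g_i(\Im\alpha_{\sigma^{(i)}}\zeta)\Big|\ll L^{-A}.$$
\end{lemma}

\begin{proof}
Divide by powers of $L$, so that all the functions are bounded by $1$. The sum becomes
$$S=\sum_\zeta\prod_{i=0}^s\phi_i(\Re\gamma_i\zeta),\qquad s=2r-1,$$
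where each $\gamma_i$ is some $\alpha_\sigma$ or $-\ii\alpha_\sigma$, and $\phi_0=(\Lambda'-\Lambda^\sharp)/L$. For $1\leq i\leq s$ put $a_i=\Re(\ii\gamma_0\overline{\gamma_i})$. Up to sign, $a_i$ is $D$ or one of the numbers \eqref{res}. Let $\mu_i$ be the law of $a_it_i$, where the $t_i$ are independent and uniform on $\{1,\dots,\lfloor T/D\rfloor\}$.

Replace $\zeta$ by $\zeta+\sum_i\ii\overline{\gamma_i}t_i$ and average over the $t_i$. Only $|\zeta|\ll T/\sqrt D$ contribute, and the factor with index $i\geq1$ does not depend on $t_i$. After $s$ applications of Cauchy--Schwarz, the average for a given $\zeta$ is at most $\Psi(\Re\gamma_0\zeta)^{1/2^s}$ in absolute value, where
$$\Psi(n):=\E_{t^{(0)},t^{(1)}}\prod_{\epsilon\in\{0,1\}^s}\phi_0\Big(n+\sum_ia_it_i^{(\epsilon_i)}\Big)\geq0 .$$
As $\gamma_0$ has coprime coordinates, each $n$ comes from $O(T/D)$ of these $\zeta$. Regard $\phi_0$ and the $\mu_i$ as living on $\Z/M_0\Z$, where $M_0$ is a sufficiently large constant multiple of $T$. H\"older's inequality gives
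\begin{equation}\label{box}
\frac Dx|S|\ll[\phi_0]_{\bmu}^{1/2^s}.
\end{equation}

We next show that $\mu_i*\mu_i'$ is usually well spread, where a dash denotes an independent copy. If $u$ is a product of $l$ specified factors $\pi_i$ or $\overline{\pi_i}$, then unique factorisation gives
$$\Prob(u=\beta)\leq\frac{2\cdot4^l\,l!}{(8H)^l|\beta|^2}\leq\frac{L^{O(1)}}{|\beta|^2},\qquad\Prob(|u|^2=n)\leq\frac{2\,l!}{H^ln}\leq\frac{L^{O(1)}}n .$$
Let $e$ be any of the factors $D$, $D/|u|^2$, $a$, $b$, $a\pm b$. Then $0<|e|\leq x$, and summing over lines where necessary we get $\Prob(e=n)\leq L^{O(1)}/|n|$. Hence $\Prob(q\mid e)\leq L^{O(1)}/q$ for all $q$. For two independent such factors and $K\geq1$, it follows that $\Prob(\gcd(e,e')>K)\leq L^{O(1)}/K$. Summing over dyadic ranges of $|u|$ likewise gives
$$\Prob\big(\min(|a|,|b|,|a\pm b|)<|u|/K\big)\leq L^{O(1)}/K .$$
So, outside an event of probability $L^{O(1)}/K$, we have $\gcd(a_i,a_i')\leq2K^9$ and $|a_i'|\geq D'/K^2$. The equation $a_it+a_i't'=n$ determines $t$ modulo $a_i'/\gcd(a_i,a_i')$, and therefore
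$$\|\mu_i*\mu_i'\|_\infty\ll\frac{DD'}{T^2}+\frac{\gcd(a_i,a_i')D'}{|a_i'|T}\ll\frac{K^{11}}{M_0}.$$

If measures $\kappa_1,\dots,\kappa_t$ all obey this bound, then Cauchy--Schwarz gives
$$[\phi_0]_{\kappa_1,\dots,\kappa_t}\ll K^{11t}M_0^{-t}\sum_h|\E_n\Delta_h\phi_0(n)|\leq K^{11t}\|\phi_0\|_{U^{t+1}(\Z/M_0\Z)}^{2^t}.$$
Splitting $\phi_0$ according to the sign of its argument shows that this norm is $\ll\|\phi_0\|_{U^{t+1}[T]}$. Lemma \ref{concat} now yields
$$\big(\E[\phi_0]_{\bmu}\big)^C\ll L^{O(1)}/K+K^{11t}\|\phi_0\|_{U^{t+1}[T]}.$$
Take $K$ to be a large power of $L$, and use Lemma \ref{leng}, \eqref{box} and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{unif}]
Put $G=F-F^\sharp$, and expand the power as an average over $2M$-tuples of sign vectors. Every power of $G(\beta)$ that occurs is a sum of $O(1)$ products $f(\Re\beta)g(\Im\beta)$. For $G$ itself, each product can be taken to have a factor $\Lambda'-\Lambda^\sharp$. So Lemma \ref{gvn} disposes of the tuples in which some vector occurs exactly once.

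Any other tuple has $r\leq M$ distinct vectors, and the proportion of such tuples is $\ll2^{-k(2M-r)}$. As $|G|\leq F+F^\sharp\ll L^j$, each of them gives
$$\ll L^{j(2M-r)}\,\E\,\frac Dx\sum_\zeta\prod_{i=1}^r(F+F^\sharp)(\alpha_{\sigma^{(i)}}\zeta).$$
By Lemma \ref{gvn} we may replace $F$ by $F^\sharp$ here. The $jr$ linear forms being sifted are pairwise independent modulo every $p\nmid\Xi$. Lemma \ref{brun}, applied on the disc $|\zeta|\leq2T/\sqrt D$, bounds the quantity under the expectation by $\ll\prod_{p\mid\Xi}(1+O(1/p))\ll L_2^{O(1)}$. The lemma follows, since $L^j2^{-k}\leq L^{-\eta}$ and $2M-r\geq M$.
\end{proof}

\section{The Local Part of $U$}\label{local}

Here we prove Lemma \ref{loc}. Put $B=A+10$ and $v=L^{c_0}$, where $c_0<1/10$ is a small absolute constant. Let $\Phi(\beta)$ be $\Re\beta$ if $j=1$ and $\Re\beta\cdot\Im\beta$ if $j=2$. We write $\Prob_\sigma$ and $\E_\sigma$ for the uniform distribution on sign vectors.

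For odd squarefree $q$, let $G_q=(\Z[\ii]/q)^\times/(\Z/q)^\times$. Conjugation acts on $G_q$ as inversion. The group $G_p$ is cyclic of order $p-\chi_4(p)$, and its squares are the classes whose norm is a quadratic residue. A unit $\beta$ modulo $p$ has $p\mid\Phi(\beta)$ exactly when its class is $\ii$ (if $j=1$), or is $1$ or $\ii$ (if $j=2$). These classes are squares.

\begin{lemma}\label{good}
With probability $1-o(1)$, both of the following hold.
\begin{enumerate}
\item[(i)] $|\E_\sigma\psi(\alpha_\sigma)|\leq L^{-1/3}$ for every odd squarefree $q\leq L^{1/10}$ and every character $\psi$ of $G_q$ with $\psi^2\neq1$.
\item[(ii)] For every prime $v<p\leq L^B$, each class of $G_p$ contains a proportion at most $v^{-1/4}$ of the $\alpha_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $L^B=(\log y)^{O(1)}$. By the Siegel--Walfisz theorem in $\Z[\ii]$ \cite{Mi}, for $q\leq L^B$ each unconditioned $\pi_i$ is uniform on $(\Z[\ii]/q)^\times$ up to a factor $1+O(1/L)$. At the cost of a factor $2$ in all probabilities, we may therefore treat the $\pi_i$ as independent and uniform in $G_q$.

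For (i), $\E_\sigma\psi(\alpha_\sigma)=\prod_i\Re\psi(\pi_i)$ then has mean square $2^{-k}\leq1/L$. There are $O(L^{1/5})$ pairs $(q,\psi)$, so (i) fails with probability $\ll L^{1/5+2/3-1}$.

For (ii), let $l$ be maximal with $3^l\leq v^{1/2}$. Examine $\pi_1,\pi_2,\dots$ in turn until $l$ of them have been accepted. Reject $\pi_i$ if $\pi_i^2$ is, in $G_p$, a product of the squares of the accepted primes with exponents $0,\pm1$, and accept it otherwise. Each rejection has conditional probability at most $2\cdot3^l/(p-1)\ll p^{-1/2}$. So four rejections occur with probability $\ll k^4p^{-2}$, which sums to $o(1)$ over $p>v$. Otherwise $l$ primes are accepted, as $l+4\leq k$. Varying their signs and fixing the others gives $2^l$ distinct classes, and $2^l\geq v^{1/4}$.
\end{proof}

Fix a tuple satisfying (i) and (ii). Call a prime $p\in(L^B,w]$ \emph{exceptional} if it divides $\Xi$, and let $\CS$ be the set of all other primes up to $w$. No $p\in\CS$ divides $D$. For $t\geq v$ put
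$$Y_t(\zeta):=\prod_{p\in\CS,\ v<p\leq t}\Big(1-\frac j{p-\chi_4(p)}\Big)^{-1}\cdot\Prob_\sigma\big(p\nmid\Phi(\alpha_\sigma\zeta)\text{ for all }p\in\CS,\ p\leq t\big).$$

\noindent\textsf{Small primes.} Let $\zeta$ be admissible and $n=D|\zeta|^2$. Both coordinates of $\alpha_\sigma\zeta$ are odd. A character with $\psi^2=1$ takes the same value at every $\alpha_\sigma$. So orthogonality and (i) give, for odd squarefree $q\leq L^{1/10}$,
$$\Prob_\sigma\big(q\mid\Phi(\alpha_\sigma\zeta)\big)=\prod_{p\mid q}\frac{j\big(1+(\frac np)\big)}{p-\chi_4(p)}+O\big(2^{\omega(q)}L^{-1/3}\big).$$
The factors at $3$ and $5$ vanish because $n\in\CN$. The others are at most $\min(\frac12,\frac4{p-1})$. If $c_0$ is small enough, the fundamental lemma gives
\begin{equation}\label{Yv}
Y_v(\zeta)\gg(\log v)^{-4}\gg L_2^{-4}\qquad\text{for every admissible }\zeta .
\end{equation}

\noindent\textsf{The other primes of $\CS$.} Consider first a model in which the residues of $\zeta$ modulo $120$ and modulo the primes $7\leq p\leq w$ are independent, each uniform among the residues that admissibility allows. The class of $\zeta$ in $G_p$ is then uniform, so $Y_t$ is a martingale in $t$.

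Let $\rho_p$ be the largest proportion of the $\alpha_\sigma$ in one class of $G_p$. For $v<p\leq L^B$ we have $\rho_p\leq v^{-1/4}$. For larger $p\in\CS$ we have $\rho_p=2^{-k}\leq1/L$, since $p\nmid\Xi$. The prime $p$ removes a proportion at most $2\rho_p$ of the sign vectors, and a proportion $O(1/p)$ in conditional mean. The normalising product is $O(\log^2p)$. Hence the increment at $p$ is $\ll(\rho_p+1/p)\log^2p$, and its conditional variance is $\ll\rho_p(\log p)^4/p$.

Put $b=v^{-1/10}$. As $\log w\leq L^{1/10}$, the increments are at most $b$, and the bounds for the conditional variances sum to at most $b^2$. Using $e^u\leq1+u+u^2$ for $|u|\leq1$, we get $\E\exp(\pm(Y_w-Y_v)/b)\leq e$. So $\E(Y_w-Y_v)^{2M}\ll b^{2M}$ in the model, for each fixed $M$.

We transfer this to the disc $|\zeta|^2\leq x/D$. There, the function $1_{\text{admissible}}\cdot(Y_w-Y_v)^{2M}$ is a linear combination of indicator functions, with coefficients of total size $L^{O(1)}$. Each indicator imposes a condition modulo $120$ and excludes $O(p)$ classes of $\Z[\ii]/p$ for every $7\leq p\leq w$. Since $w^{L_2^2}=x^{o(1)}$, Lemma \ref{brun} shows that its average over the disc is the product of its local densities, up to an arbitrary negative power of $L$. Thus
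$$\sum_{\zeta\text{ admissible}}(Y_w-Y_v)^{2M}\ll b^{2M}x/D.$$
Taking $M$ large and using \eqref{Yv}, we get $Y_w(\zeta)\gg L_2^{-4}$ for all but $O(xL^{-A}/D)$ admissible $\zeta$.

\noindent\textsf{Exceptional primes.} There are $O(L^6)$ of these. The number of $\zeta$ in the disc for which one of them divides some $\Phi(\alpha_\sigma\zeta)$ is $\ll L^62^kL^{-B}x/D\ll xL^{-A}/D$. For all other $\zeta$ in the disc,
$$U^\sharp(\zeta)=Y_w(\zeta)\prod_{p\leq w}\Big(1-\frac1p\Big)^{-j}\prod_{p\in\CS,\ p>v}\Big(1-\frac j{p-\chi_4(p)}\Big)\gg Y_w(\zeta).$$
This proves Lemma \ref{loc}, and with it Proposition \ref{key}.

\section{Upper Bound: An Extremal Sequence}\label{upper}

We now prove Theorem \ref{main}(b). Starting from the indicator of $\CN\cap[1,x]$, we move mass off the represented integers without changing any sum over multiples of $d\leq x^\vartheta$.

Put $u=x^{1/L_2^2}$ and divide $(u,\infty)$ into intervals $(t,t(1+L^{-10})]$. A \emph{block} is the set of primes in one such interval and one reduced class modulo $120$. It has $\gg tL^{-10}/\log t$ elements. A \emph{cell} is a set
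$$\mathcal C=\{mp_1\cdots p_r:\ p_i\in B_i\},$$
where $P^+(m)\leq u$ and $B_1,\dots,B_r$ are distinct blocks. Cells are disjoint, and both $n\bmod120$ and $r_0(n)$ are constant on each. Call a cell \emph{good} if it lies in $\CN\cap(xL^{-10},x]$, and $m\leq x^{(1-\vartheta)/2}$ and $r\leq\eta L_2$.

All but $O(xL^{-9})$ elements of $\CN\cap[1,x]$ lie in good cells. Indeed, this bound covers the integers outside $[2xL^{-10},x(1-L^{-9})]$ and those with two prime factors, possibly equal, in one block. It covers those with $r>\eta L_2$, since $\sum_{u<p\leq x}1/p\ll\log L_2$. Those whose $u$-smooth part exceeds $x^{(1-\vartheta)/2}$ number $\ll x\exp(-cL_2^2)$ for some $c>0$, by Rankin's trick. Since $\sum_{n\leq x}r_0(n)^2\ll xL$, the elements outside good cells contribute $O(xL^{-4})$ to $\sum r_j(n)$.

On a good cell, let $E_i$ be the operator which averages over $p_i\in B_i$ and keeps the other primes fixed. We claim that
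\begin{equation}\label{line}
E_ir_j(n)\ll r_0(n)L^{-j}L_2^{O(1)}.
\end{equation}
This is the sieve argument of \cite{Sa}. Put $n'=n/p_i$. A representation of $n'p$ has the form $\beta\pi$ with $|\beta|^2=n'$ and $|\pi|^2=p$. If there is one, then $r_0(n)=2r_0(n')$. For each of the $4r_0(n')$ values of $\beta$, sift the annulus $t<|\pi|^2\leq t(1+L^{-10})$ by the primes $\ell\leq t^{1/100}$ with $\ell\nmid2n'$, removing the $\pi$ with $\ell\mid|\pi|^2\Phi(\beta\pi)$. The removed classes have density $(j+1+\chi_4(\ell))/\ell+O(\ell^{-2})$, so $\ll tL^{-10}(\log t)^{-j-1}L_2^{O(1)}$ points remain. Only $O(t^{0.51})$ points give $\beta\pi$ a coordinate of size at most $t^{1/100}$. As $\log t\geq L/L_2^2$, the claim follows.

Call a good cell \emph{light} if $r_0\leq L^{j-2\eta}$ on it. On a light cell, let $\mathcal R$ be the support of $r_j$, and write
$$(I-E_1)\cdots(I-E_r)=I-K.$$
The operator $K$ is a signed sum of fewer than $2^r\leq L^\eta$ non-empty products of the $E_i$. By \eqref{line}, $\|K\phi\|_\infty\leq\frac12\|\phi\|_\infty$ for every $\phi$ supported on $\mathcal R$. The contraction principle gives a solution of $\phi=1_{\mathcal R}(1+K\phi)$ with $\|\phi\|_\infty\leq2$. On this cell set
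$$a:=1-(I-K)\phi .$$
Then $a=0$ on $\mathcal R$, and $a=1+K\phi\in[0,2]$ on the rest of the cell. For $n\in\CN\cap[1,x]$ outside the light cells, set $a_n=1$.

Let $d\leq x^\vartheta$. On a good cell $p_1\cdots p_r>x^\vartheta$, so some $B_i$ contains no prime factor of $d$. The condition $d\mid n$ then does not depend on $p_i$. As $(I-K)\phi$ lies in the image of $I-E_i$, it sums to zero over the multiples of $d$ in the cell. Hence
$$\sum_{d\mid n}a_n=\frac x{60d}+O(1)\qquad(d\leq x^\vartheta,\ \gcd(d,30)=1),$$
and $(a_n)$ is regular of level $x^\vartheta$.

It remains to bound the contribution of the good cells that are not light. Choose $\tau>0$ with $2^\tau=\lambda$, so that $j\tau=\lambda\log\lambda$. By \eqref{line} and \eqref{lambda}, these cells contribute
$$\ll\frac{L_2^{O(1)}}{L^j}\sum_{n\leq x}r_0(n)\Big(\frac{r_0(n)}{L^{j-2\eta}}\Big)^\tau\ll xL^{-j+\lambda-1-\lambda\log\lambda+O(\eta)}=xL^{-\theta_j+O(\eta)}$$
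to $\sum a_nr_j(n)$. Since $\theta_j<4$, taking $\eta$ small proves Theorem \ref{main}(b).

\section{Lower Bound}\label{lower}

The next proposition contains Theorem \ref{main}(a).

\begin{prop}\label{sieveprop}
Let $(a_n)$ be regular of level $Q$ and mass $X$. Suppose that either
\begin{enumerate}
\item[(i)] $Q=x^\vartheta$ with $\frac12<\vartheta<1$ fixed, or
\item[(ii)] $Q=x^{1/2}e^{-\sqrt L}$, and for all squarefree $c\leq x^{1/100}$ coprime to $30$ and all primes $\ell\equiv3\pmod4$ in $[x^{0.49},x^{1/2}]$,
\begin{equation}\label{switch}
\sum_{\ell'\in\CP,\ \ell'\geq\ell}a_{2c\ell\ell'}\ll\frac{g(c)X}{\ell L}L_2^{O(1)}.
\end{equation}
\end{enumerate}
Then $\sum_{r_j(n)\geq1}a_n\geq XL^{-\theta_j-\varepsilon}$ for every fixed $\varepsilon>0$ and all large $x$.
\end{prop}

\begin{proof}
By (R1) and Cauchy--Schwarz, a set of $O(xL^{-A})$ integers carries mass $O(XL^{3C/2-A/2})$. We may therefore ignore the exceptions in Proposition \ref{key}, and also the $n$ divisible by the square of a prime exceeding $y$. It suffices to prove
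\begin{equation}\label{goal}
\sum_{n\in\CF(\CD)}a_n\geq XL^{-\theta_j-O(\eta)}.
\end{equation}
By (R2), $\sum_{D\in\CD_0}|g(D)-1/D|\leq((H+C/L)^k-H^k)/k!=o(H^k/k!)$. So
$$\Gamma:=\sum_{D\in\CD}g(D)=L^{1-\theta_j+O(\eta)}.$$

Let $b_n=a_n$ if the product of the odd primes $p\leq z$ dividing $n$ lies in $\CD$, and let $b_n=0$ otherwise. For squarefree $d$ with $P^-(d)>z$, write $\sum_{d\mid n}b_n=g(d)Y+R_d'$, where
$$Y:=X\sum_{D\in\CD}g(D)\prod_{7\leq p\leq z,\ p\nmid D}(1-g(p))\gg\frac{X\Gamma}{L_2^{O(1)}\log z}.$$
Let $R_q$ be the remainders in (R3), and put $Z=z^{2L_2^2}$. For each $d$ and $D$, apply Lemma \ref{brun} to the weights $a_n$ with $dD\mid n$. A given modulus $q$ arises from at most $\tau(q)$ pairs $(d,D)$, so
$$\sum_{d\leq Q/Z}|R_d'|\ll xL^{-A}+\sum_{q\leq Q}\tau(q)|R_q|\ll xL^{-A}.$$
The last step uses Cauchy--Schwarz, (R3), and the bound
$$\sum_{q\leq Q}\tau(q)^2|R_q|\leq\sum_na_n\tau(n)^3+X\prod_{7\leq p\leq x}(1+4g(p))\ll xL^{O(1)}.$$

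We now sift $(b_n)$ by the primes $p\equiv3\pmod4$ with $z<p<z_1$. By (R2), Lemma \ref{half} applies. Note that $n/2\equiv1\pmod4$ for $n\in\CN$, so $n$ has an even number of prime factors $\equiv3\pmod4$, counted with multiplicity.

In case (i), take $z_1=\sqrt x$ and $s=\vartheta+\frac12$. The survivors have mass $\gg Y(\log z/L)^{1/2}$ and have no prime factor $\equiv3\pmod 4$. Apart from those we ignore, they lie in $\CF(\CD)$. This gives \eqref{goal}.

In case (ii), put $\xi=L^{-\eta/2}$, $z_1=x^{1/2-\xi}$ and $s=1+\xi$. Then $z_1^s\leq Q/Z$, and the survivors have mass
\begin{equation}\label{surv}
\gg Y\Big(\frac{\log z}L\Big)^{1/2}\xi^{1/2}\gg\frac{X\Gamma\,\xi^{1/2}}{L_2^{O(1)}(L\log z)^{1/2}}.
\end{equation}
Apart from those we ignore, a survivor outside $\CF(\CD)$ has the form $2Dm\ell\ell'$. Here $z_1\leq\ell\leq\ell'$ are primes $\equiv3\pmod4$, we have $Dm\leq x^{2\xi}$, and $m$ is a product of distinct primes $\equiv1\pmod4$ exceeding $z$. Since $\sum_{z_1\leq\ell\leq\sqrt x}1/\ell\ll\xi$, \eqref{switch} bounds the mass of these integers by
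$$\ll\frac{X\Gamma\xi L_2^{O(1)}}L\prod_{\substack{z<p\leq x^{2\xi}\\ p\equiv1\,(4)}}(1+g(p))\ll\frac{X\Gamma\,\xi^{3/2}L_2^{O(1)}}{(L\log z)^{1/2}}.$$
This is of smaller order than \eqref{surv}, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apps}(a)]
Take $x=N$ and $I=(\sqrt N/4,\sqrt N/2]$. Sums of two non-zero squares modulo $5$ take the values $0,\pm2$, so there are units $u_1,u_2$ with $N-u_1^2-u_2^2\equiv\pm2\pmod5$. Let $a_n$ count the pairs of primes $p_i\in I$ with $p_i\equiv u_i\pmod5$ and $N-p_1^2-p_2^2=n$. This sequence is supported on $\CN$, and satisfies (R1) with
$$X=\Big(\frac14\int_I\frac{dt}{\log t}\Big)^2\asymp\frac N{L^2}.$$
Let $\rho(d)$ count the pairs of units with $a^2+b^2\equiv N\pmod d$, and put $g(d)=\rho(d)/\varphi(d)^2$. Then $g(p)\leq2/(p-1)$, and $g(p)=1/p+O(p^{-2})$ for $p\nmid N$. This gives (R2).

Let $E(q,a)$ be the error in the prime number theorem for the primes of $I$ in the class $a\bmod q$. For each $a$ there are at most $2^{\omega(d)}$ values of $b$, and each class contains $O(\sqrt N/d)$ integers of $I$. So the sum in (R3) is
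$$\ll\sqrt N\sum_{d\leq Q}\frac{2^{\omega(d)}}{\varphi(d)}\sideset{}{^*}\sum_{a\,(5d)}|E(5d,a)|\ll\sqrt NL^2\Big(\sum_{q\leq5Q}\ \sideset{}{^*}\sum_{a\,(q)}E(q,a)^2\Big)^{1/2}.$$
For $Q=N^{1/2}e^{-\sqrt L}$, the Barban--Davenport--Halberstam theorem bounds the double sum by $O(NL^{-A})$. This gives (R3).

We turn to \eqref{switch}. If $\ell\mid N$, then $p_1=p_2=\ell$, so there is at most one solution. If there is one, then $g(c)\geq c^{-2}$, and the bound holds. Suppose that $\ell\nmid N$. The conic $a^2+b^2\equiv N\pmod\ell$ has $\ell+1$ points. Its non-trivial additive character sums are Kloosterman sums up to sign, so they are at most $2\sqrt\ell$ in size by Weil's bound. Completing sums, the number of $(a,b)\in I^2$ on this conic and in a given class modulo $e\leq N^{1/50}$ is
$$\frac{|I|^2(\ell+1)}{e^2\ell^2}+O\big(\ell^{1/2}(\sqrt N/\ell+L)^2\big)=\frac{|I|^2(\ell+1)}{e^2\ell^2}+O(N^{0.27}).$$
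The pairs counted in \eqref{switch} lie in $\rho(c)$ classes modulo $c$. In each class, apply an upper bound sieve of level $N^{1/100}$ with the primes $p\nmid30cN$, removing the pairs with $p\mid ab(N-a^2-b^2)$. These pairs have density $3/p+O(p^{-2})$, and the total remainder in each class is $O(N^{0.3})$. The sum in \eqref{switch} is therefore $\ll\rho(c)NL_2^3/(c^2\ell L^3)$, as required.

Proposition \ref{sieveprop}, with $j=2$ and with $j=1$, now gives the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apps}(b) and (c)]
For (b), take $x=N$ and choose $n_0\in\{2,98\}$ with $\gcd(N-n_0,120)=1$. Let $a_n$ be the indicator of the $n\equiv n_0\pmod{120}$ for which $N-n$ is a prime in $(N/2,N)$. Here $X\asymp N/L$, and $g(d)=1/\varphi(d)$ if $\gcd(d,N)=1$, while $g(d)=0$ otherwise. Conditions (R1) and (R2) are clear, and (R3) is the Bombieri--Vinogradov theorem. The sum in \eqref{switch} is empty if $\gcd(c,N)>1$. Otherwise \eqref{switch} is the usual upper bound for the number of prime pairs $\ell'$, $N-2c\ell\ell'$. Part (c) is the same, with $n+h$ a prime in $(x/4,x/2]$ and $h$ in place of $N$ in the definition of $g$.
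\end{proof}

\section{Short Intervals}\label{shortsec}

We prove Theorem \ref{short}. We may assume that $\varepsilon<1/2$, and by a dyadic decomposition it suffices to treat $t\in(x/2,x]$. Take $\CD$ from Proposition \ref{key}, with $\eta$ small in terms of $\varepsilon$. If $n\equiv2\pmod{120}$ and $n=2Dm$ with $D\in\CD$ and $P^-(m)>z$, put
$$V(n):=1,\qquad W(n):=r_0(m).$$
Otherwise put $V(n)=W(n)=0$. Thus $n\leq x$ and $W(n)>0$ imply $n\in\CF(\CD)$.

\begin{lemma}\label{corr}
Let $0<|h|\leq L^4$, let $I\subset(x/2,x]$ be an interval, and let $Y\in\{V,W\}$. Then
$$\sum_{n\in I}(W-2V)(n)Y(n+h)\ll xL^{-A}.$$
\end{lemma}

\begin{proof}
We treat $Y=W$. The case $Y=V$ is the same, with the trivial count of a progression in place of Lemma \ref{tolev}. If $V(n)=1$, then $m\equiv1\pmod4$. Apart from square $m$, which are negligible, this gives
$$r_0(m)-2=2\sum_{d\mid m,\ 1<d<\sqrt m}\chi_4(d).$$
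Write $n+h=2D'm'$. Detect $P^-(m/d)>z$ and $P^-(m')>z$ by M\"obius sums over $e\mid m/d$ and $e'\mid m'$, and keep only the terms with $\omega(e),\omega(e')\leq L_2^2$. The truncation affects only the $n$ with $\max(\omega(n),\omega(n+h))>L_2^2$, each by at most $(\tau(n)\tau(n+h))^{O(1)}$. It therefore costs $O(2^{-L_2^2}xL^{O(1)})$.

Fix $D,D',e,e'$. If the congruence conditions not involving $d$ are compatible, they confine $m'$ to one class $a$ modulo a $z$-smooth number $q_0=x^{o(1)}$. It remains to estimate
$$\sum_{\substack{1<d<\sqrt x\\ P^-(d)>z}}\chi_4(d)\sum_{\substack{m'\in J_d,\ m'\equiv a\,(q_0)\\ 2D'm'\equiv h\,(d)}}r_0(m'),$$
where $J_d$ is an interval whose length is at most $x/D'$ and is non-increasing in $d$. Since $\gcd(d,2D'hq_0)=1$, Lemma \ref{tolev} evaluates the inner sum as
$$\frac\pi4\,\frac{\varrho_a(q_0)}{q_0^2}\,\frac{|J_d|}d\prod_{p\mid d}\Big(1-\frac{\chi_4(p)}p\Big)+O(x^{1/3+o(1)}).$$
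The error terms total $x^{5/6+o(1)}$, and the product is $1+O(L/z)$. Separating the largest prime factor of $d$ and using the prime number theorem modulo $4$, we have
$$\sum_{1<d\leq t,\ P^-(d)>z}\frac{\chi_4(d)}d\ll L^{-A}\qquad(t\leq x).$$
By partial summation, the main terms give $\ll L^{-A}(x/D')\varrho_a(q_0)/q_0^2$. Finally, Lemma \ref{tolev} with modulus $q_0$ shows that the sum of $(x/D')\varrho_a(q_0)/q_0^2$ over $D,D',e,e'$ is
$$\ll x+\sum_{x/2<n\leq x}\tau(n)^2\tau(n+h)^3\ll xL^{O(1)}.\qedhere$$
\end{proof}

By Lemma \ref{brun}, the mean of $V(n)$ over the $n\equiv2\pmod{120}$ in $(x/2,x]$ is $\nu+O(L^{-A})$, where
$$\nu:=\sum_{D\in\CD}\frac1D\prod_{7\leq p\leq z}\Big(1-\frac1p\Big)=L^{-\theta_j+O(\eta)}.$$
For $0<|h|\leq L^4$, the multipliers $D,D'$ of $n$ and $n+120h$ must be coprime. The same lemma bounds the mean of $V(n)V(n+120h)$ by $(1+o(1))\nu^2\mathfrak S(h)$, where
$$\mathfrak S(h):=\prod_{p\geq7}\Big(1-\frac1{(p-1)^2}\Big)\prod_{p\mid h,\ p\geq7}\Big(1+\frac1{p-2}\Big);$$
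the primes dividing $DD'$ change the density only by a factor $1+O(k/y)$. The function $\mathfrak S$ has mean value $1$. Also, $\sum_{m\leq t,\,P^-(m)>z}r_0(m)^2\ll tL^\eta/\log z$ for $\sqrt x\leq t\leq x$. So the mean of $(W-2V)^2$ is $\ll\nu L^\eta$.

Let $K=\lfloor L^{\theta_j+\varepsilon}/240\rfloor$, so that $K\nu/L^\eta\to\infty$. Average over $t\equiv2\pmod{120}$ in $(x/2,x-120K]$. The estimates above and Lemma \ref{corr} give
$$\E_t\Big(\sum_{i\leq K}V(t+120i)-K\nu\Big)^2=o(K^2\nu^2),\qquad\E_t\Big(\sum_{i\leq K}(W-2V)(t+120i)\Big)^2\ll K\nu L^\eta .$$
Hence $\sum_{i\leq K}W(t+120i)\geq K\nu$ for almost all such $t$. By Cauchy--Schwarz, the exceptions in Proposition \ref{key} have total weight $\sum W(n)\ll xL^{(1-A)/2}=o(x\nu)$. They therefore contribute $o(K\nu)$ to almost all of these sums. So almost every progression $\{t+120i:1\leq i\leq K\}$ contains an integer $n$ with $r_j(n)\geq L^{\eta/2}$. This proves Theorem \ref{short}.

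\begin{thebibliography}{99}

\bibitem{BB} V. Blomer and J. Br\"udern, \emph{Prime paucity for sums of two squares}, Bull. Lond. Math. Soc. 40 (2008), 457--462.

\bibitem{Er} P. Erd\H{o}s, \emph{On additive properties of squares of primes, I}, Nederl. Akad. Wetensch. Proc. 41 (1938), 37--41.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. 57, 2010.

\bibitem{Gou} H. Gou, \emph{Moments of the number of representations as sums of two prime squares}, arXiv:2607.08985.

\bibitem{GSS} A. Granville, C. Sabuncu and A. Sedunova, \emph{The multiplication table constant and sums of two squares}, arXiv:2308.14911.

\bibitem{Gr} G. Greaves, \emph{On the representation of a number in the form $x^2+y^2+p^2+q^2$ where $p,q$ are odd primes}, Acta Arith. 29 (1976), 257--274.

\bibitem{GP} B. Green and S. Peluse, \emph{Sums of four squares of primes}, arXiv:2612.18845.

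\bibitem{GS} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem{Iw1} H. Iwaniec, \emph{Primes of the type $\varphi(x,y)+A$ where $\varphi$ is a quadratic form}, Acta Arith. 21 (1972), 203--234.

\bibitem{Iw2} H. Iwaniec, \emph{The half dimensional sieve}, Acta Arith. 29 (1976), 69--95.

\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{Ku} B. Kuca, \emph{Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control}, arXiv:2304.10793.

\bibitem{Le} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17995.

\bibitem{Mi} T. Mitsui, \emph{Generalized prime number theorem}, Jpn. J. Math. 26 (1956), 1--42.

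\bibitem{Ri} G. J. Rieger, \emph{\"Uber die Summe aus einem Quadrat und einem Primzahlquadrat}, J. Reine Angew. Math. 231 (1968), 89--100.

\bibitem{Sa} C. Sabuncu, \emph{On the moments of the number of representations as sums of two prime squares}, Int. Math. Res. Not. (2024).

\bibitem{Sun} Sun, \emph{Lagrange's four-square theorem with two prime and two almost prime variables}, arXiv:2612.17112.

\bibitem{To} D. I. Tolev, \emph{On the remainder term in the circle problem in an arithmetic progression}, arXiv:1106.3474.

\end{thebibliography}

\end{document}
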